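\documentclass[12pt]{amsart}
\usepackage[text={400pt,640pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tchi}{\widetilde\chi}

\begin{document}

\title[Anomalous diffusion in quasiperiodic media]{Anomalous diffusion and nonexistence of correctors in Diophantine quasiperiodic media}
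\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smoothness and a Diophantine condition do not suffice for the homogenization of uniformly elliptic operators with quasiperiodic coefficients. We construct a planar vector field $\bb$, which is a trigonometric polynomial with algebraic frequencies, such that the diffusion generated by $\Delta+\bb\cdot\nabla$ has variance comparable to $t^{2\nu}$ for some $\nu<\frac12$. It satisfies no central limit theorem under any normalization, has no invariant density and no sublinear corrector, and violates the Liouville theorem. Thus Kozlov's theory for equations in divergence form does not extend to general drifts. A lattice version shows that the theorems of Alili and Sinai on Diophantine random walks fail in dimension two. The proof constructs a nontrivial renormalization fixed point, which is brought within reach of perturbation theory by taking many frequencies.
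\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal summary of results}
We study the large-scale behavior of the operator
\begin{equation}\label{e.L}
L=\Delta+\bb(x)\cdot\nabla\qquad\mbox{in }\R^d
\end{equation}
and of the diffusion $X_t$ which it generates. If $\bb$ is smooth and periodic, the answer is classical~\cite{BLP}. There is a periodic invariant density, $X_t$ satisfies a central limit theorem, and for each unit vector $e$ there is a bounded \emph{corrector} $\phi$, solving
\begin{equation}\label{e.corrector}
L\left(e\cdot x+\phi\right)=\mbox{constant}\qquad\mbox{in }\R^d.
\end{equation}
Our question is whether this remains true when $\bb$ is smooth and quasiperiodic, with Diophantine frequencies.

\smallskip

For equations in divergence form, Kozlov~\cite{K} proved that these two hypotheses give bounded correctors. Armstrong, Gloria and Kuusi~\cite{AGK} found a different proof, based on the large-scale Lipschitz estimates of~\cite{ASh}, which also covers a class of almost periodic coefficients. Recently Niu, Wang, Xu and Zhuge~\cite{NWXZ} obtained Lipschitz estimates and sublinear correctors for arbitrary frequencies, with sharp growth rates in the Diophantine case. This theory applies to~\eqref{e.L} when $\bb$ is a gradient, or is divergence free, with a smooth quasiperiodic potential or stream function. In these cases the invariant density is known in advance. For a general drift it is one of the unknowns.

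\smallskip

General drifts are understood in one dimension, where the results are usually stated for random walks. Alili~\cite{Al} and Sinai~\cite{Si} proved the central limit theorem in every smooth Diophantine environment, and there is always an invariant density~\cite{Si}. See~\cite{DG} for walks on a strip. The known counterexamples use Liouville frequencies~\cite{DFS,Cz} or coefficients of low regularity~\cite{Ch}. To our knowledge, the smooth Diophantine case has remained open in dimensions $d\geq2$.

\smallskip

We show that the answer is negative, already for $d=2$, for a trigonometric polynomial, and for algebraic frequencies. The effective diffusivity on scale $R$ decays like a power of $R$. Anomalous diffusion of this type is known for media which are given infinitely many scales from the outset, see Ben Arous and Owhadi~\cite{BO} and Armstrong, Bou-Rabee and Kuusi~\cite{ABK1,ABK2}. Here the drift has finitely many Fourier modes, and the equation itself generates the remaining scales.

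\smallskip

The mechanism can be described in three steps. We say that a mode of the drift with frequency $\xi$ has \emph{strength} $\ep$ if its amplitude is $\ep|\xi|$. This is the scale-invariant measure of its size.

\begin{enumerate}
\item[(I)] Two modes of strength $\ep$, with frequencies $\xi_0\approx K\xi_1$ for an integer $K$, produce an effective drift with the low frequency $\xi_0-K\xi_1$ and amplitude of order $\ep^{K+1}|\xi_0|$. In divergence form this drift would be a derivative, and would carry the small factor $|\xi_0-K\xi_1|$ instead of $|\xi_0|$.
\smallskip
\item[(II)] If $|\xi_0-K\xi_1|\approx\ep^K|\xi_0|$, the new mode again has strength $\ep$. We choose frequencies with $|\xi_{j+1}|\approx|\xi_j|/K$ such that $\xi_j-K\xi_{j+1}$ is a rotation of $\xi_{j+n}$. With $\ep^K\approx K^{-n}$, the first $n$ modes then produce all the others, one after another.
\smallskip
\item[(III)] When $n$ is large, $\ep$ is small. Each scale can then be integrated out by a Neumann series, and it multiplies the diffusivity by about $1-2\ep^2$.
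\end{enumerate}
The main difficulty is to control all the other resonances in a dense group of frequencies, through infinitely many scales. We do this with a weight which measures the cheapest way of writing a frequency as a sum of the $\xi_j$ and their rotations.

\smallskip

Several ingredients are borrowed. The elimination of a scale is a version of the smooth Feshbach map~\cite{BCFS}, and is close to the scheme of~\cite{BGK} in KAM theory. Rotational symmetry is used to remove the mean drift and the anisotropy, as in~\cite{BK}. A critical fixed point sustained by a few resonances is the accepted picture for the breakup of invariant tori~\cite{ED,Mac}, where Koch~\cite{Ko} constructed one with computer assistance. In our problem the number of frequencies supplies a small parameter, and no computer is needed.

\subsection{Quasiperiodic drifts with algebraic frequencies}
We consider fields
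\begin{equation}\label{e.qp}
\bb(x)=F(Mx),
\end{equation}
where $F$ is an $\R^2$-valued trigonometric polynomial on the torus $\R^m/2\pi\Z^m$, and $M$ is an $m\times2$ matrix with real algebraic entries such that $M^tz\neq0$ for $z\in\Z^m\setminus\{0\}$. By Liouville's inequality there are then $A,\theta>0$ such that
\begin{equation}\label{e.dioph}
|M^tz|\geq A|z|^{-\theta}\qquad\mbox{for all }z\in\Z^m\setminus\{0\}.
\end{equation}
If the plane is rotated by an angle whose tangent is algebraic and lies outside the field generated by the entries of $M$, then each component of $M^tz$ satisfies such a bound. This is the form of the Diophantine condition used in~\cite{AGK}.

Trigonometric polynomials with frequencies in $M^t\Z^m$ are identified with functions on the torus. A probability measure $\mu$ on the torus is \emph{stationary} if $\int Lu\,d\mu=0$ for all such polynomials $u$.

\subsection{Main results}
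We write $\EE_x$ for the expectation given $X_0=x$, and $\tau_R$ for the exit time from $B_R(X_0)$. The notation $f\asymp g$ means that $f/g$ is bounded above and below by positive constants, which may depend on $\bb$.

\begin{theorem}\label{t.main}
There exist a field $\bb$ on $\R^2$ of the form~\eqref{e.qp} and an exponent $\gamma>0$ such that, with $\nu:=1/(2+\gamma)$, the following hold.
\begin{enumerate}
\item[(i)] Uniformly in $x\in\R^2$ and $R,t\geq1$,
\begin{equation*}
\EE_x[\tau_R]\asymp R^{2+\gamma},\qquad
\EE_x|X_t-x|^2\asymp\EE_x\left|X_t-\EE_xX_t\right|^2\asymp t^{2\nu}.
\end{equation*}
\item[(ii)] No stationary measure is absolutely continuous. For no starting point and no choice of $m_t\in\R^2$ and $s_t>0$ does $(X_t-m_t)/s_t$ converge in law, as $t\to\infty$, to an absolutely continuous measure.
\item[(iii)] For no unit vector $e$ and no value of the constant does~\eqref{e.corrector} have a solution with $\phi(x)=o(|x|)$ as $|x|\to\infty$.
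\item[(iv)] There is a nonconstant solution of $Lu=0$ in $\R^2$ satisfying $u(x)=O(|x|^{1-\gamma})$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

By (i), the solution of $-\Delta u-R\,\bb(Rx)\cdot\nabla u=1$ in $B_1$ with zero boundary values satisfies $u(0)\asymp R^\gamma$, so even qualitative homogenization fails. By (iv), there is no large-scale Lipschitz estimate, and no large-scale $C^{0,\alpha}$ estimate for $\alpha>1-\gamma$.

Our field has the form $\bb=\nabla U+\nabla^\perp\psi$, with trigonometric polynomials $U$ and $\psi$ which can be taken arbitrarily small in $L^\infty$. Each of the two parts alone, multiplied by any constant, has bounded correctors by~\cite{AGK}.

\smallskip

The same phenomenon occurs for random walks. Stationary measures are now those of the environment seen from the walker.

\begin{theorem}\label{t.walk}
There exist $m\geq1$, $A,\theta>0$, vectors $\vartheta_1,\vartheta_2\in\R^m$ with algebraic entries satisfying
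\begin{equation*}
\max_{i=1,2}\operatorname{dist}(k\cdot\vartheta_i,\Z)\geq A|k|^{-\theta}\qquad\mbox{for all }k\in\Z^m\setminus\{0\},
\end{equation*}
and trigonometric polynomials $P_z\geq\frac17$ on $\R^m/\Z^m$ with sum one, indexed by $z\in\{\pm e_1,\pm e_2,\pm(e_1-e_2)\}$, such that the walk on $\Z^2$ which jumps from $x$ to $x+z$ at rate $P_z(x_1\vartheta_1+x_2\vartheta_2)$ satisfies (i) and (ii) of Theorem~\ref{t.main}.
\end{theorem}

The examples are critical, in that their amplitudes are tuned. The drift $\lambda\bb$ with $|\lambda|\leq\frac12$ is diffusive (Remark~\ref{r.sub}), and we prove nothing about $\lambda>1$. The number of frequencies is very large, and we do not know the smallest possible one.

\subsection{Outline of the paper}
Section~\ref{s.weight} introduces the frequencies and the weight, and is purely arithmetic. In Section~\ref{s.rg} we define the renormalization map and find a drift whose orbit converges to a nontrivial fixed point. Theorem~\ref{t.main} is deduced in Section~\ref{s.proof}, and Theorem~\ref{t.walk} in Section~\ref{s.walk}.

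\section{A weight adapted to a cascade of resonances}\label{s.weight}

Throughout, $K\geq1000$ is an even integer, fixed in Lemma~\ref{l.linear}, and $n$ is a multiple of $10$ which is sufficiently large depending on $K$. Constants $C,c>0$ depend only on $K$. The symbol $o(1)$ denotes a quantity which tends to zero as $n\to\infty$, uniformly in all other variables. We set $J:=2\lceil\log n\rceil$.

\smallskip

Identify $\R^2$ with $\CC$, so that $\xi^\perp=i\xi$. Let $\omega:=e^{i\pi/3}$ and let $\cU$ be the set of sixth roots of unity. Since $|1-\omega r^n|^2=1-r^n+r^{2n}$, the intermediate value theorem gives an algebraic number $r\in(\frac1{K+1},\frac1K)$ with $Kr=|1-\omega r^n|$. Note that $n^{-C}\leq r^J\leq n^{-10}$. Define
\begin{equation*}
S\zeta:=K^{-1}(1-\omega r^n)\,\overline\zeta,\qquad \xi_j:=S^{j-J}1\quad(j\in\Z).
\end{equation*}
The map $S$ is $r$ times a reflection. Hence it is symmetric, $S^2=r^2$ and $|\xi_j|=r^{j-J}$, with $\xi_j=r^{j-J}$ for even $j$. The resonances are
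\begin{equation}\label{e.resonance}
\xi_j-K\xi_{j+1}=\eta_j\,\xi_{j+n},\qquad \eta_j:=\omega^{(-1)^j}.
\end{equation}
For even $j$ this is the definition of $S$, and applying $S$ gives the odd case. Let $\Gamma$ be the $\Z[\omega]$-module generated by the $\xi_j$. It satisfies $S\Gamma=\Gamma$.

\smallskip

For $j\leq n$, the six elements of $\cU\xi_j$ are the \emph{letters of index $j$}. We give them the cost
\begin{equation*}
\kappa_j:=\begin{cases}
1+Kj/n&\mbox{if }0\leq j\leq n,\\
1+3j/(4n)&\mbox{if }-n/5\leq j\leq0,\\
17/20&\mbox{if }j\leq-n/5.
\end{cases}
\end{equation*}
For $q\in\Z[\omega]$, let $|q|_1$ be the least number of elements of $\cU$ with sum $q$. This is the restriction of the norm whose unit ball is the convex hull of $\cU$, so $|q|\leq|q|_1\leq2|q|$. A \emph{word} for $\xi\in\Gamma$ is a finite representation $\xi=\sum_{j\leq n}c_j\xi_j$ with $c_j\in\Z[\omega]$, and its cost is $\sum_j\kappa_j|c_j|_1$. For $\xi\neq0$, let $\ell(\xi)$ be the least cost of a word for $\xi$. Words exist by~\eqref{e.resonance}, and the minimum is attained because only finitely many costs lie below any given number. We set $\ell(0):=1$.

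\smallskip

The important statement below is the last one. Under the rescaling $S^{-1}$, the cost of a letter of positive index drops by $K/n$. This will exactly match the growth of a drift under rescaling. The cost of every other small nonzero frequency drops faster.

\begin{proposition}\label{p.weight}
\begin{enumerate}
\item[(a)] Any $n$ consecutive $\xi_j$ form a basis of $\Gamma$ over $\Z[\omega]$.
\item[(b)] We have $\ell(\xi+\xi')\leq\ell(\xi)+\ell(\xi')$ and $\ell(S^{-1}\xi)\leq\ell(\xi)$. If $|\xi|\leq|\xi_0|$, then $\ell(\xi)\geq1$.
\item[(c)] If $\xi$ is a letter of index $j\in\{0,\ldots,n\}$, then $\ell(\xi)=\kappa_j$.
\item[(d)] If $0<|\xi|\leq|\xi_1|$ and $\xi$ is not a letter, then $\ell(S^{-1}\xi)\leq\ell(\xi)-\frac{6K}{5n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Words can be added and shifted, $\kappa_j$ is nondecreasing, and two letters cost more than $1$. This gives (b).

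\smallskip

\emph{Step 1.} Carries. Given a word $(c_j)$ for $\xi$, extended by zero to $j>n$, define $q_j\in\Z[\omega]$ recursively by $q_j=0$ for very negative $j$ and
\begin{equation}\label{e.carry}
c_j=q_j-Kq_{j-1}-\eta_jq_{j-n}.
\end{equation}
For $t\in\Z$, summation and~\eqref{e.resonance} give
\begin{equation}\label{e.rewrite}
\sum_{j\leq t}c_j\xi_j=q_t\xi_t+\sum_{t-n<j<t}\eta_jq_j\,\xi_{j+n}.
\end{equation}
Put $Q:=\sum_{j<t}|q_j|_1$, $N_-:=\sum_{j\leq t}|c_j|_1$ and $N_+:=\sum_{j>t}|c_j|_1$. If $|\xi|\leq|\xi_{t+1}|$, then
\begin{equation}\label{e.carrybounds}
N_-\geq(K-2)Q-|q_t|_1\qquad\mbox{and}\qquad|q_t|_1\leq2r(1+N_++Q).
\end{equation}
The first bound is the triangle inequality in~\eqref{e.carry}. The second follows by solving~\eqref{e.rewrite} for $q_t$, since its left side is $\xi-\sum_{j>t}c_j\xi_j$.

\smallskip

\emph{Step 2.} The proof of (a). Any $n$ consecutive $\xi_j$ generate $\Gamma$, by~\eqref{e.resonance}. For independence it suffices, applying a power of $S$, to consider a word for $0$ supported in $\{0,\ldots,n-1\}$. By~\eqref{e.carrybounds}, $Q$ stays bounded as $t\to\infty$, so $(q_j)$ has finite support. If $q_i$ were its last nonzero entry, then $i\geq0$ and $c_{i+n}\neq0$, which is impossible. So all $q_j$ and $c_j$ vanish.

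\smallskip

\emph{Step 3.} Let $0<|\xi|\leq|\xi_1|$ and let $(c_j)$ be a cheapest word for $\xi$. Shifting it gives a word for $S^{-1}\xi$ whose cost is smaller by
\begin{equation*}
g:=\frac Kn\sum_{j\geq1}|c_j|_1+\frac3{4n}\sum_{-n/5<j\leq0}|c_j|_1.
\end{equation*}
We claim that, if $g<\frac{6K}{5n}$, then the word is a single letter of positive index.

First take $t=-n/5$. Then $N_+<\frac85K$, so $|q_t|_1\leq4+Q$. Suppose $Q\geq1$. Then the left side of~\eqref{e.rewrite} costs at least $\frac{17}{20}(K-7)Q$, and the right side at most $5Q+(1+\frac45K)Q$. This contradicts minimality. Hence $Q=0$, so that $c_j=q_j=0$ for $j<-n/5$ and $|c_{-n/5}|_1\leq4$.

Now take $t=0$. Then $N_+\leq1$ and $N_-\leq\frac85K+4$. By~\eqref{e.carrybounds}, $(K-3)Q\leq\frac85K+5$, so $Q\leq1$ and then $q_0=0$. If $Q=1$, the part of the word with indices $j\leq0$ is $u(\xi_i-K\xi_{i+1})$, with $u\in\cU$ and $-n/5\leq i<0$. It can be replaced by one letter of index $i+n$. This is cheaper, because
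\begin{equation*}
\kappa_i+K\kappa_{i+1}\geq(K+1)\Big(1+\frac{3i}{4n}\Big)>K+1+\frac{Ki}n=\kappa_{i+n}.
\end{equation*}
So $Q=0$, and the claim follows.

The claim proves (d). It also shows that $g\geq K/n$ in every case. Thus $\ell(\xi_j)\geq\ell(\xi_{j-1})+K/n$ for $1\leq j\leq n$. Since $\ell(\xi_0)=1$ and $\ell(\xi_j)\leq\kappa_j$, we obtain (c).
\end{proof}

By (a), $\Gamma=M^t\Z^{2n}$ for a matrix $M$ as in~\eqref{e.qp}. We now define the small parameters and the weight:
\begin{equation*}
\delta:=r^{n/K},\quad\ep:=(K!)^{1/K}\delta,\quad\sigma:=\frac1{10K},\quad h:=\delta^\sigma,\quad w(\xi):=\delta^{-(1-\sigma)\ell(\xi)}.
\end{equation*}
The numbers $\delta$, $\ep$ and $h$ are exponentially small in $n$, so they absorb factors $n^C$.

\section{Renormalization}\label{s.rg}

\subsection{The renormalization map}
Write $\ee_\xi(x):=e^{i\xi\cdot x}$ and $D:=-i\nabla$. We consider operators $W=\sum_{\xi\in\Gamma}\ee_\xi W_\xi(D)$ with complex-valued symbols $W_\xi(\zeta)$. They compose according to
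$(WV)_\xi(\zeta)=\sum_{\xi'}W_{\xi-\xi'}(\zeta+\xi')V_{\xi'}(\zeta)$.
With $\|f\|_{C^5}:=\sum_{|\alpha|\leq5}\|\partial^\alpha f\|_{L^\infty}/\alpha!$, set
\begin{equation*}
\|W\|:=\sum_{\xi}w(\xi)\|W_\xi\|_{C^5},\qquad\|W\|_0:=\sum_\xi\|W_\xi\|_{C^5}.
\end{equation*}
Both norms are submultiplicative, by Proposition~\ref{p.weight}(b). We identify a function $f(\zeta)$ with the multiplier $f(D)$. Composing with it on either side multiplies these norms by at most $\|f\|_{C^5}$.

Let $\cB$ be the Banach space of those $W$ with $\|W\|<\infty$ such that
\begin{equation*}
W_\xi(0)=0,\quad W_{\omega\xi}(\omega\zeta)=W_\xi(\zeta),\quad W_\xi(\zeta)=0\ \mbox{ if }|\xi|>6\mbox{ or }|\zeta|>4.
\end{equation*}
We call $W\in\cB$ \emph{real} if its symbols are real-valued. It then preserves real functions. Since $|\xi_0|\geq6$, we have
\begin{equation}\label{e.twonorms}
\|W\|_0\leq\delta^{1-\sigma}\|W\|\qquad\mbox{for }W\in\cB.
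\end{equation}

Fix smooth real radial cutoffs $\chi$ and $\tchi$, independent of $K$, with $\chi=1$ on $B_{3/2}$, $\tchi=1$ on $B_3$, and supports in $B_2$ and $B_4$ respectively. Define
\begin{equation*}
\chi_r(\zeta):=\chi(\zeta/r),\qquad G_1:=\frac{1-\chi}{|\zeta|^2},\qquad G:=\frac{1-\chi_r}{|\zeta|^2}.
\end{equation*}
By the rotational symmetry, $W_0(\zeta)=-z(W)|\zeta|^2+O(|\zeta|^3)$ for a number $z(W)$. We call $W$ \emph{normalized} if $z(W)=0$. The operator
\begin{equation*}
\cN W:=(1+z(W))^{-1}\left(W+z(W)|\zeta|^2\tchi\right)
\end{equation*}
is normalized. On functions with Fourier support in $B_3$ it satisfies
\begin{equation}\label{e.normalize}
\Delta+W=(1+z(W))(\Delta+\cN W).
\end{equation}

The rescaled operator $W^S$ is defined by $W(v\circ S)=r^2(W^Sv)\circ S$, that is, $W^S_\xi(\zeta)=r^{-2}W_{S\xi}(S\zeta)$. We have $\|W^S\|\leq C\|W\|$ by Proposition~\ref{p.weight}(b). For $W\in\cB$ with $\|W\|\leq c$, we set
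\begin{equation*}
\cR_0W:=\chi\left[W(1-GW)^{-1}\right]^S\tchi,\quad Z(W):=1+z(\cR_0W),\quad\cR W:=\cN\cR_0W.
\end{equation*}
These are holomorphic in $W$, and $\cR_0W,\cR W\in\cB$. The map $\cR$ eliminates the frequencies larger than $r$, rescales, and divides by the new diffusivity $Z(W)$. The precise statement is~\eqref{e.intertwine} below.

\subsection{An almost invariant family of operators}
Let $a=(a_0,\ldots,a_{n-1})$, where $a_j=(\alpha_j,\beta_j)\in\CC^2$, and let $|a|$ be the largest modulus of these $2n$ numbers. Regarding $\xi$ and $\xi^\perp$ as vectors in $\R^2$, put
\begin{equation*}
p_\xi:=\ep\Big(\alpha_j\,\xi+(-1)^j\frac{\beta_j}{\sqrt3}\,\xi^\perp\Big)\qquad\mbox{for }\xi\in\cU\xi_j,\ 0\leq j<n.
\end{equation*}
Summing over these $6n$ letters, we define
\begin{equation}\label{e.drift}
\bb_a(x):=\sum_\xi p_\xi\sin(\xi\cdot x),\qquad B(a):=\bb_a\cdot\nabla=\sum_\xi\ee_\xi\,p_\xi\cdot D.
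\end{equation}
Since $S$ reverses orientation, $B(a)^S$ has the same form, with $a_j$ attached to the letters of index $j-1$. Eliminating the frequencies larger than one from $\Delta+B$, where $B=B(a)$, leads to
\begin{equation}\label{e.Psi}
\Psi(a):=\sum_{p\geq1}\chi\,(BG_1)^{p-1}B\,\tchi.
\end{equation}
Expanding each $B$ gives one \emph{term} for each ordered sequence of $p$ letters. Its frequency is the sum of these letters.

We have $\ep|\xi_j|=Cr^{-J}\delta^{\kappa_j}$ for $0\leq j\leq n$. Hence the letters of index $j$ contribute at most
\begin{equation}\label{e.lettersize}
C|a_j|\,r^{-J}h^{\kappa_j}
\end{equation}
to $\|BG_1\|+\|B\tchi\|$. Thus, for $|a|\leq C$, the terms with at least $p$ letters have total norm at most $(n^Ch)^p$. In particular $\Psi$ is a holomorphic map into $\cB$, with $\|\Psi(a)\|\leq n^Ch$.

\smallskip

The linearization of $\cR_0$ at zero is $V\mapsto\chi V^S\tchi$. The next lemma says that it is a contraction, apart from the drifts whose frequency is a letter. For $V\in\cB$, let $\pi V\in(\CC^2)^n$ be the amplitudes for which $p_\xi=\nabla V^S_\xi(0)$ for all letters of index $0,\ldots,n-1$. They exist by the rotational symmetry.

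\begin{lemma}\label{l.linear}
If $K$ is large enough, then every normalized $V\in\cB$ satisfies
\begin{equation*}
\left\|\chi\left(V^S-B(\pi V)\right)\tchi\right\|\leq\tfrac14\|V\|\qquad\mbox{and}\qquad|(\pi V)_j|\leq Cr^Jh^{-\kappa_j}\|V\|.
\end{equation*}
\end{lemma}

\begin{proof}
The second bound follows from $|\nabla V^S_{\xi_j}(0)|\leq C\|V\|/w(\xi_{j+1})$ and Proposition~\ref{p.weight}(c).

In the first bound only frequencies $|\xi|\leq6$ appear. The symbol of $V^S-B(\pi V)$ at $\xi$ is $r^{-2}f(S\zeta)$, where $f$ is $V_{S\xi}$ minus its Taylor polynomial of degree $i-1$ at the origin. Here $i=3$ if $\xi=0$, $i=2$ if $S\xi$ is a letter, and $i=1$ otherwise. By Taylor's formula its contribution to the norm is at most
\begin{equation*}
C_0\,r^{i-2}\frac{w(\xi)}{w(S\xi)}\cdot w(S\xi)\|V_{S\xi}\|_{C^5},
\end{equation*}
with $C_0$ independent of $K$. Recall that $\delta^{K/n}=r$. By Proposition~\ref{p.weight}, the ratio of the weights is at most $1$, $r^{1-\sigma}$ and $r^{6(1-\sigma)/5}$ in the three cases. The prefactor is therefore at most $C_0r^{1/10}$. We fix $K$ so that $C_0K^{-1/10}\leq\frac14$.
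\end{proof}

We next show that $\cR$ acts on the amplitudes almost as the explicit map
\begin{equation*}
H(a):=\left(a_1,\ldots,a_{n-1},(P,P)\right),\qquad P:=\tfrac12\alpha_1^{K-1}(\alpha_1\beta_0+\alpha_0\beta_1).
\end{equation*}

\begin{proposition}\label{p.step}
Let $|a|<2$ and let $V\in\cB$ be normalized, with $\|V\|<nh^{K+1}$. Then
\begin{equation*}
\cR\left(\cN\Psi(a)+V\right)=\cN\Psi(a')+V',\qquad a':=H(a)+\pi V,
\end{equation*}
where $V'\in\cB$ is normalized and
\begin{equation*}
|a'-H(a)|\leq n^{-3},\qquad\|V'\|\leq\tfrac12nh^{K+1}.
\end{equation*}
The map $(a,V)\mapsto(a',V')$ is holomorphic and preserves reality.
\end{proposition}

\begin{proof}
The identity defines $V'$, so only the estimates need proof. The first follows from Lemma~\ref{l.linear}, since $\kappa_j\leq K+1$.

\smallskip

\emph{Step 1.} We reduce the second estimate to
\begin{equation}\label{e.almostinv}
\|\cR_0\Psi(a)-\Psi(H(a))\|\leq Ch^{K+1}.
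\end{equation}
A term of $\Psi$ with frequency zero has at least two letters, so $|z(\Psi(a))|\leq n^C\delta^2$, and likewise for $a'$. If $W$ is normalized and $\|W\|\leq c$, then $|z(\cR_0W)|\leq C\|W\|_0^2\leq C\delta^{2-2\sigma}$. As $w(0)\leq\delta^{-1}$, each application of $\cN$ in the statement therefore changes its argument by at most $\delta^{1/2}\leq h^{K+2}$. Expanding the series, and using~\eqref{e.lettersize} for the amplitudes $\pi V$, we obtain
\begin{align*}
\cR(\cN\Psi(a)+V)&=\cR_0\Psi(a)+\chi V^S\tchi+O(n^Ch^{K+2}),\\
\cN\Psi(a')&=\Psi(H(a))+\chi B(\pi V)\tchi+O(n^Ch^{K+2}).
\end{align*}
So~\eqref{e.almostinv} and Lemma~\ref{l.linear} give $\|V'\|\leq(C+\frac14n+n^Ch)h^{K+1}$, which suffices.

\smallskip

\emph{Step 2.} We isolate the resonant terms. Note that $\tchi G\chi=G-G_1$. Substituting $G=G_1+\tchi G\chi$ in the series for $B(1-GB)^{-1}$ and rescaling, we find
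\begin{equation}\label{e.semigroup}
\cR_0\Psi(a)=\sum_{p\geq1}\chi\,(B^SG_1)^{p-1}B^S\,\tchi.
\end{equation}
The letters here have indices $-1,\ldots,n-2$, and those of index $-1$ obey the bound~\eqref{e.lettersize} for $j=0$. The terms which use only the indices $0,\ldots,n-2$ are the same in~\eqref{e.semigroup} and in $\Psi(H(a))$, and they cancel. The following terms have total norm at most $n^Ch^{K+2}$:
\begin{itemize}
\item those with at least $K+2$ letters;
\item those with a letter of index $n-1$ and at least one other letter, because $h^{\kappa_{n-1}}\leq Ch^{K+1}$;
\item those with at most $K+1$ letters in which letters of index $-1$ occur and add up to zero.
\end{itemize}
In the last case there are at least two letters of index $-1$, each of unweighted size at most $n^C\delta$. The weight of the total frequency is at most $\delta^{-1}$ times the product of the weights of the other letters, so these terms contribute at most $n^C\delta$.

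Consider a remaining nonzero term of~\eqref{e.semigroup}, and measure frequencies in units of $\xi_0=r^{-J}$. Its frequency has modulus at most $6r^J$, while its letters of index $-1$ have a sum of modulus at least $K$. There are at most $K$ other letters. Unless $K$ of them have index $0$, their sum has modulus at most $K-1+r$, which is too small. So the term consists of one letter $u\xi_{-1}$ and $K$ letters of index $0$. Since $\xi_{-1}/\xi_0=K+O(r^n)$ and $\Z[\omega]$ is discrete, the latter add up to $-Ku\xi_0$. Each of them is therefore $-u\xi_0$.

By symmetry we may take $u=1$. It remains to compare the sum of the $K+1$ orderings of these letters with the one-letter term of $\Psi(H(a))$ of the same frequency
\begin{equation*}
\xi:=\xi_{-1}-K\xi_0=\overline\omega\,\xi_{n-1}=\overline\omega\,Kr^{n-J}\left(1+O(r^n)\right).
\end{equation*}

\smallskip

\emph{Step 3.} We compute the resonance. In units of $\xi_0$, each proper nonempty partial sum of the letters is within $O(r^n)$ of a nonzero integer. So $G_1=|\cdot|^{-2}$ at all intermediate frequencies, and the sum of the orderings has the symbol
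\begin{equation*}
\chi(\zeta+\xi)\tchi(\zeta)\,\ep^{K+1}r^{-2J}f(r^J\zeta),
\end{equation*}
where $f(0)=0$ and $\|f\|_{C^5(B_{1/2})}\leq C$. Thus $r^{-2J}f(r^J\zeta)=r^{-J}\nabla f(0)\cdot\zeta+O(1)$ in $C^5(B_4)$.

We compute $\nabla f(0)$, up to $O(r^n)$, by taking the letters to be exactly $K$ and $-1$. The letter which acts first contributes, respectively,
\begin{equation*}
K\Big(\alpha_0\zeta_1-\frac{\beta_0}{\sqrt3}\zeta_2\Big)=:K\Lambda_0\qquad\mbox{or}\qquad-\Big(\alpha_1\zeta_1+\frac{\beta_1}{\sqrt3}\zeta_2\Big)=:-\Lambda_1.
\end{equation*}
A later letter, acting at the frequency $k\in\Z\setminus\{0\}$, contributes $K\alpha_0/k$ or $-\alpha_1/k$, including the factor $k^{-2}$ from $G_1$. Let $i$ be the number of letters which act before the letter $K$. The ordering with $i=0$ gives $K\Lambda_0\alpha_1^K/K!$, as $K$ is even. For $1\leq i\leq K$ we get
\begin{equation*}
-\Lambda_1\cdot\frac{\alpha_1^{i-1}}{(i-1)!}\cdot\frac{K\alpha_0}{-i}\cdot\frac{(-\alpha_1)^{K-i}}{(K-i)!}=\frac{K\alpha_0\alpha_1^{K-1}\Lambda_1}{K!}\,(-1)^i\binom Ki.
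\end{equation*}
Since $\sum_{i=1}^K(-1)^i\binom Ki=-1$, the total is
\begin{equation*}
\frac{K\alpha_1^{K-1}}{K!}\left(\alpha_1\Lambda_0-\alpha_0\Lambda_1\right)=-\frac2{\sqrt3}\,\frac{KP}{K!}\,\zeta_2.
\end{equation*}
Using $\ep^K=K!\,r^n$, we find that the symbol, apart from the cutoffs, is
\begin{equation}\label{e.newmode}
-\tfrac2{\sqrt3}\,\ep Kr^{n-J}P\,\zeta_2+O(\ep^{K+1}).
\end{equation}
On the other hand, $n-1$ is odd, so $B(H(a))$ has $p_\xi=\ep P(\xi-\xi^\perp/\sqrt3)$. As $\overline\omega(1-i/\sqrt3)=-2i/\sqrt3$, its symbol $p_\xi\cdot\zeta$ is also given by~\eqref{e.newmode}. The difference has norm at most $C\ep^{K+1}w(\xi)\leq Ch^{K+1}$. This proves~\eqref{e.almostinv}.
\end{proof}

\subsection{A critical orbit}
The point $a_j=(1,1)$ is an unstable fixed point of $H$. We tune the initial amplitudes so that the true orbit stays near it. We use the theorem of Earle and Hamilton~\cite{EH}: a holomorphic map from the open unit ball of a complex Banach space into a smaller concentric ball has a unique fixed point, to which the iterates of the origin converge in norm at a geometric rate.

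In view of Theorem~\ref{t.walk}, we allow the initial family to be perturbed. Let $\Psi^\sharp:\{|a|<2\}\to\cB$ be holomorphic, real for real $a$, and such that
\begin{equation}\label{e.sharp}
\|\cN\Psi^\sharp(a)-\cN\Psi(a)\|\leq h^{K+1}.
\end{equation}
For Theorem~\ref{t.main} we take $\Psi^\sharp=\Psi$.

\begin{proposition}\label{p.orbit}
There are real amplitudes $a^0$ such that the operators $W_k:=\cR^k\cN\Psi^\sharp(a^0)$ are defined for all $k\geq0$ and converge geometrically in $\cB$ to a fixed point $W_*$ of $\cR$. Moreover, if $\mathbf1$ denotes the amplitudes $a_j=(1,1)$, then $|a^0-\mathbf1|=o(1)$ and, uniformly in $k$,
\begin{equation}\label{e.orbit}
\|W_k-\chi B(\mathbf1)\tchi\|_0=o(1)\ep,\quad\|W_k\|_0\leq C\ep,\quad Z(W_k)=1-(2+o(1))\ep^2.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Coordinates. Write $\alpha_j=e^{x_j}$ and $\beta_j=e^{x_j}(1+y_j)$. Consider the space of triples $s=(x,y,V)$, with $V\in\cB$ normalized, with the norm whose open unit ball is given by
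\begin{gather*}
|x_0|<\frac2n,\qquad|x_j|<\frac1n+\frac j{n^2}\quad(1\leq j<n),\\
|y_j|<\frac2n-\frac j{n^2}\quad(0\leq j<n),\qquad\|V\|<nh^{K+1}.
\end{gather*}
On this ball Proposition~\ref{p.step} gives a holomorphic map $\Theta(s)=(x',y',V')$. Up to errors $O(n^{-3})$, it satisfies $x_j'=x_{j+1}$ and $y'_j=y_{j+1}$ for $j\leq n-2$, and
\begin{equation*}
x'_{n-1}=x_0+Kx_1+\log\Big(1+\frac{y_0+y_1}2\Big),\qquad y'_{n-1}=0.
\end{equation*}

\smallskip

\emph{Step 2.} We solve forward for $(x_0,y,V)$ and backward for $x_1,\ldots,x_{n-1}$. Let $(s^k)_{k\geq0}$ be a sequence in the open unit ball for the supremum norm, with amplitudes $a^k$. Define a new sequence $(\hat s^k)$ as follows. For each $k\geq0$, write $\Theta(s^k)=(x',y',V')$ and set
\begin{align*}
(\hat x_0^{k+1},\hat y^{k+1},\hat V^{k+1})&:=(x_0',y',V'),\\
\hat x^k_{j+1}&:=x^k_{j+1}+x^{k+1}_j-x'_j\qquad(1\leq j\leq n-2),\\
\hat x^k_1&:=x_1^k+K^{-1}\left(x^{k+1}_{n-1}-x'_{n-1}\right).
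\end{align*}
Finally set $\hat x^0_0:=0$, $\hat y^0:=0$ and $\hat V^0:=\cN\Psi^\sharp(a^0)-\cN\Psi(a^0)$.

By Step 1, up to errors $O(n^{-3})$,
\begin{equation*}
|\hat x_0|\leq\frac1n+\frac1{n^2},\quad|\hat x_1|\leq\frac7{Kn},\quad|\hat x_{j+1}|\leq\frac1n+\frac j{n^2},\quad|\hat y_j|\leq\frac2n-\frac{j+1}{n^2}.
\end{equation*}
Also $\|\hat V\|\leq\frac12nh^{K+1}$. So $(s^k)\mapsto(\hat s^k)$ is a holomorphic map of the unit ball into the ball of radius $1-\frac1{3n}$. Its fixed point is real, being the limit of the iterates of the origin. It satisfies $s^{k+1}=\Theta(s^k)$, and therefore $W_k=\cN\Psi(a^k)+V^k$.

For $k\geq1$, $\hat s^k$ is a function of $(s^{k-1},s^k,s^{k+1})$ which does not depend on $k$. Hence the $i$th iterate of the origin is constant in the range $k\geq i$. Since the iterates converge geometrically, $\|s^{k+1}-s^k\|$ decays geometrically in $k$. This proves the convergence of $W_k$.

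\smallskip

\emph{Step 3.} The proof of~\eqref{e.orbit}. We have $\|W_k-\chi B(a^k)\tchi\|\leq n^Ch^2$ and $|a^k-\mathbf1|\leq C/n$. Only letters of index $j\geq J$ survive in $\chi B(a)\tchi$, so $\|\chi B(a)\tchi\|_0\leq C\ep|a|$. With~\eqref{e.twonorms}, this gives the first two bounds.

The number $z$ is unchanged by rescaling, so $Z(W_k)=1+z(W_kGW_k)+O(\ep^3)$. Here we may replace $W_k$ by $\chi B(\mathbf1)\tchi$, with an error $o(1)\ep^2$. As $G$ vanishes near the letters of index $j>J$, only $\cU\xi_J=\cU$ contributes. Near $\zeta=0$, the symbol of the product at frequency zero is
\begin{align*}
-\sum_{\xi\in\cU}\frac{\left(p_\xi\cdot(\zeta+\xi)\right)(p_\xi\cdot\zeta)}{|\zeta+\xi|^2}
&=\sum_{\xi\in\cU}\left(2(p_\xi\cdot\xi)(p_\xi\cdot\zeta)(\xi\cdot\zeta)-(p_\xi\cdot\zeta)^2\right)+O(|\zeta|^3)\\
&=3\left(2\ep^2-\tfrac43\ep^2\right)|\zeta|^2+O(|\zeta|^3),
\end{align*}
where we used $p_\xi\cdot\xi=\ep$ and $|p_\xi|^2=\frac43\ep^2$. This gives the last bound.
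\end{proof}

\section{The proof of Theorem~\ref{t.main}}\label{s.proof}

We take $\bb:=\bb_{a^0}$, with $a^0$ from Proposition~\ref{p.orbit}, and write $B:=B(a^0)$ and $L_k:=\Delta+W_k$. The time scale which belongs to the length $r^{-N}$ is
\begin{equation*}
T_N:=r^{-2N}\Big(\left(1+z(\Psi(a^0))\right)\prod_{k<N}Z(W_k)\Big)^{-1}.
\end{equation*}
Define $\gamma$ by $r^\gamma=Z(W_*)$. By Proposition~\ref{p.orbit},
\begin{equation}\label{e.gamma}
\gamma=(2+o(1))\frac{\ep^2}{\log K}>0\qquad\mbox{and}\qquad T_N\asymp r^{-(2+\gamma)N}.
\end{equation}

We first turn the renormalization into an exact multiscale expansion. Let $\cX$ be the space of smooth functions whose gradient grows at most linearly and whose Fourier transform is supported in $\overline B_2$.

\begin{lemma}\label{l.expansion}
The operators $E:=(1-G_1B)^{-1}$ and $E_k:=(1-GW_k)^{-1}$ are well defined on $\cX$. For $v\in\cX$ and $N\geq0$, set
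\begin{equation*}
v_N:=v,\qquad v_k:=E_k(v_{k+1}\circ S)\quad(0\leq k<N),\qquad\cE_Nv:=Ev_0.
\end{equation*}
Then $v_k\in\cX$, the function $\cE_Nv$ is smooth, and
\begin{equation}\label{e.exact}
L\,\cE_Nv=T_N^{-1}\,(L_Nv)\circ S^N.
\end{equation}
If $|\nabla v(x)|\leq1+\lambda|x|$ for some $\lambda\in[0,1]$, then
\begin{equation}\label{e.close}
|\cE_Nv-v\circ S^N|\leq o(1)(1+\lambda r^N|x|),\qquad|L_Nv-\Delta v|\leq o(1)(1+\lambda|x|).
\end{equation}
\end{lemma}

\begin{proof}
Let $|\nabla f|\leq1+\lambda|x|$. If $g\in C^5$ is supported in $\overline B_4$ and $g(0)=0$, then the kernel of $g(D)$ and its first two derivatives have integral zero and are bounded by $C\|g\|_{C^5}(1+|y|)^{-5}$. Integrating them against $f(x-y)-f(x)$ gives, for $W\in\cB$,
\begin{equation}\label{e.kernel}
|\nabla^iWf|\leq C\|W\|_0(1+\lambda|x|)\qquad(i=0,1,2).
\end{equation}
This applies to $GW_k$, so by~\eqref{e.orbit} the Neumann series for $E_k$ converges and
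\begin{equation}\label{e.Ek}
|\nabla^i(E_kf-f)|\leq C\ep(1+\lambda|x|)\qquad(i=0,1,2).
\end{equation}
The kernel of $G_1$ and its gradient are integrable against every polynomial, and $\|\bb\|_{L^\infty}\leq n^C\ep$. So the series for $E$ converges as well, and
\begin{equation}\label{e.E}
|Ef-f|+|\nabla(Ef-f)|\leq o(1)(1+\lambda|x|).
\end{equation}
Both series are two-sided inverses on the $C^1$ functions whose gradient grows at most linearly. Each $W_k$ is the sum of a multiplier and an operator whose leftmost factor is $\chi$. Hence $E_k$ preserves $\cX$.

Since $\Delta G=\chi_r-1$, the function $u=E_kf=f+GW_ku$ satisfies
$L_ku=\Delta f+\chi_rW_k(1-GW_k)^{-1}f$. Taking $f=v\circ S$ with $v\in\cX$ and using~\eqref{e.normalize}, we obtain
\begin{equation}\label{e.intertwine}
L_kE_k(v\circ S)=r^2Z(W_k)\,(L_{k+1}v)\circ S.
\end{equation}
In the same way $LEv=(\Delta+\Psi(a^0))v=(1+z(\Psi(a^0)))L_0v$ in the sense of distributions, so $Ev$ is smooth. These identities give~\eqref{e.exact}.

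By~\eqref{e.Ek} and induction, $|\nabla v_k(x)|\leq(2r)^{N-k}(1+\lambda r^{N-k}|x|)$. Summing the errors~\eqref{e.Ek} and~\eqref{e.E} over the scales gives the first bound in~\eqref{e.close}. The second is~\eqref{e.kernel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
\emph{Step 1.} The proof of (i). Fix the starting point $x$ and $N\geq0$. Write $R=r^{-N}$, $T=T_N$, $\tau=\tau_R$ and $\bar y=S^Nx$. Let
\begin{equation*}
v(y):=2-\cos(y_1-\bar y_1)-\cos(y_2-\bar y_2),\qquad u:=\cE_Nv.
\end{equation*}
We have $0\leq v\leq\frac12|y-\bar y|^2$, and $v\geq\frac13$ on $\partial B_1(\bar y)$. By Lemma~\ref{l.expansion},
\begin{equation*}
u=v\circ S^N+o(1),\qquad|TLu|\leq3\ \mbox{ in }\R^2,\qquad TLu\geq1\ \mbox{ in }B_R(x).
\end{equation*}
Dynkin's formula at the time $t\wedge\tau$ now gives
\begin{equation*}
\EE_x[t\wedge\tau]\leq T\qquad\mbox{and}\qquad\tfrac13\PP_x[\tau\leq t]-o(1)\leq3T^{-1}\EE_x[t\wedge\tau].
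\end{equation*}
Hence $T/10\leq\EE_x[\tau]\leq T$. With~\eqref{e.gamma} and monotonicity in $R$, this proves the estimate for the exit times.

We also get $\PP_x[\tau\leq T/100]\leq\frac1{10}$, for every $x$. Let $t\leq T/100$. By the strong Markov property, $\PP_x[|X_t-x|\geq2iR]\leq10^{-i}$ for all integers $i\geq1$, so
\begin{equation}\label{e.fourth}
\EE_x|X_t-x|^4\leq CR^4.
\end{equation}
Dynkin's formula at the time $t$ gives
\begin{equation*}
\frac{\EE_x|X_t-x|^2}{2R^2}+o(1)\geq\EE_xu(X_t)-u(x)\geq\Big(\frac9{10}-\frac3{10}\Big)\frac tT.
\end{equation*}
Applied to $\cE_Nv$ for linear $v$, it gives $|\EE_xX_t-x|\leq o(1)R$. Given $t\geq1$, choose $N$ with $T_{N-1}\leq100t\leq T_N$. Then $t/T\geq c$, so the variance is at least $cR^2$. Since $R\asymp t^\nu$, this completes the proof of (i).

\smallskip

\emph{Step 2.} There is no invariant density. Let $v(y):=e^{iy_1}$ and $u_N:=\cE_Nv$. Then $|u_N|\leq2$ and
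\begin{equation}\label{e.test}
T_NLu_N=\sum_{\xi\in\Gamma}g_N(\xi)\,\ee_{S^N\xi},
\end{equation}
where $g_N(\xi)$ are the Fourier coefficients of $L_Nv$. By Proposition~\ref{p.orbit}, $g_N\to g_*$ in $\ell^1(\Gamma)$, and
\begin{equation}\label{e.nonzero}
g_*(0)=(W_*)_{-1}(1)=-(1+o(1))\ep\neq0.
\end{equation}
The Neumann series defining $u_N$ also converge in the norm $\sum_\xi(1+|\xi|^2)|\hat u(\xi)|$. So a stationary measure $\mu$ satisfies $\int Lu_N\,d\mu=0$, that is,
$\sum_\xi g_N(\xi)\int\ee_{S^N\xi}\,d\mu=0$.
For $\xi\neq0$ the characters $\ee_{S^N\xi}$, $N\geq0$, are distinct. If $\mu$ were absolutely continuous, the Riemann--Lebesgue lemma would give $g_*(0)=0$, contrary to~\eqref{e.nonzero}.

\smallskip

\emph{Step 3.} There is no central limit theorem. Suppose that $(X_t-m_t)/s_t$ converges in law to an absolutely continuous measure, with characteristic function $\varphi$. Let $X'$ be an independent copy of $X$. By (i) and~\eqref{e.fourth}, the variables $t^{-\nu}(X_t-X'_t)$ are tight and have no subsequence tending to zero in probability. Hence $s_t/t^\nu$ is bounded above and below for large $t$.

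Characteristic functions converge locally uniformly. So there is $c_1>0$ such that, for each $t>0$ and $\xi\neq0$,
\begin{equation*}
\limsup_{N\to\infty}\left|\EE_x\,\ee_{S^N\xi}(X_{tT_N})\right|\leq\varphi^*(t,\xi):=\sup\left\{|\varphi(\zeta)|:|\zeta|\geq c_1t^\nu|\xi|\right\}.
\end{equation*}
Apply Dynkin's formula to $u_N$ on $[0,AT_N]$, use~\eqref{e.test}, and let $N\to\infty$. This yields
\begin{equation*}
|g_*(0)|\leq\frac4A+\sum_{\xi\neq0}|g_*(\xi)|\,\frac1A\int_0^A\varphi^*(t,\xi)\,dt.
\end{equation*}
Since $\varphi$ vanishes at infinity, the right side tends to zero as $A\to\infty$. This contradicts~\eqref{e.nonzero}, and (ii) is proved.

\smallskip

\emph{Step 4.} The proof of (iii). Suppose that $u=e\cdot x+\phi$ has $Lu$ constant and $\phi(x)/|x|\to0$. By interior estimates, $\nabla u$ grows at most linearly. The constant is zero, because $\EE_0u(X_t)=O(t^\nu)$ by (i).

From $Lu=0$ we get $(1-G_1B)u=\chi u$. So $v_0:=\chi u\in\cX$ satisfies $u=Ev_0$, and $L_0v_0=0$. Similarly, if $v_k\in\cX$ and $L_kv_k=0$, then $(1-GW_k)v_k=\chi_rv_k$. By~\eqref{e.intertwine}, the function $v_{k+1}:=(\chi_rv_k)\circ S^{-1}\in\cX$ then solves $L_{k+1}v_{k+1}=0$. Explicitly, $v_k=\chi(D)(u\circ S^{-k})$.

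For even $k$ we thus have $r^kv_k=e\cdot x+\chi(D)\left(r^k\phi(r^{-k}\cdot)\right)$. The last term and its derivatives, divided by $1+|x|$, tend to zero uniformly. Passing to the limit with~\eqref{e.kernel}, we find
\begin{equation*}
0=W_*(e\cdot x)=-i\sum_\xi\left(e\cdot\nabla(W_*)_\xi(0)\right)\ee_\xi.
\end{equation*}
But by~\eqref{e.orbit}, $\nabla(W_*)_\xi(0)=\ep(\xi+\xi^\perp/\sqrt3+o(1))$ for $\xi\in\cU$. These vectors span $\R^2$, a contradiction.

\smallskip

\emph{Step 5.} The proof of (iv). Apply Lemma~\ref{l.expansion} to $v(x)=x_1$, and put $d_k:=\nabla v_k(0)$. We claim that, for $k<N$,
\begin{equation}\label{e.cone}
|\nabla v_k(x)-d_k|\leq\ep^{1/2}|d_k||x|,\qquad|d_k|=r\left(1+(3+o(1))\ep\right)|d_{k+1}|.
\end{equation}
The first bound is trivial for $k=N$. Assume it for $k+1$, and let $f:=v_{k+1}\circ S$ and $q:=Sd_{k+1}$. Then $|\nabla f-q|\leq r\ep^{1/2}|q||x|$. By~\eqref{e.kernel} and~\eqref{e.orbit},
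\begin{equation*}
v_k-f=\ep\sum_{\xi\in\cU}\Big(\xi+\frac{\xi^\perp}{\sqrt3}\Big)\cdot q\,\sin(\xi\cdot x)+o(1)\ep|q|(1+|x|),
\end{equation*}
and the error has the same bound after one or two differentiations. Hence $d_k=q+3\ep(q-q^\perp/\sqrt3)+o(1)\ep|q|$ and $|\nabla v_k-d_k|\leq(r\ep^{1/2}+C\ep)|q||x|$. This proves~\eqref{e.cone}.

Now let $u_N:=(\cE_Nv-\cE_Nv(0))/|d_0|$. By~\eqref{e.E}, $|\nabla u_N(0)|\geq\frac12$. Since $\cE_Nv=\cE_kv_k$, the bounds~\eqref{e.close} and~\eqref{e.cone} give
\begin{equation*}
\sup_{|x|\leq r^{-k}}|u_N|\leq C\frac{|d_k|}{|d_0|}\leq Cr^{-k}(1+2\ep)^{-k}\leq Cr^{-(1-\gamma)k}\qquad(0\leq k\leq N),
\end{equation*}
where the last inequality uses~\eqref{e.gamma}. By~\eqref{e.exact}, $|Lu_N|\leq T_N^{-1}|d_0|^{-1}\leq Cr^N$. Interior $W^{2,p}$ estimates show that a subsequence converges in $C^1_{\rm loc}$, and its limit is the required solution.
\end{proof}

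\begin{remark}\label{r.sub}
For the drift $\lambda\bb$ with $|\lambda|\leq\frac12$, statement (i) holds with $\gamma=0$. Indeed, the map of Proposition~\ref{p.step} fixes the origin and sends the set
\begin{equation*}
\Big\{|\alpha_j|,|\beta_j|<\frac34-\frac j{8n}\mbox{ for all }j,\quad\|V\|<nh^{K+1}\Big\}
\end{equation*}
into a smaller multiple of itself. This set contains $(\lambda a^0,0)$. By the Schwarz lemma the orbit tends to zero geometrically, so $T_N\asymp r^{-2N}$. Lemma~\ref{l.expansion} and Step 1 above need only $\|W_k\|_0\leq C\ep$, which still holds.
\end{remark}

\section{Random walks}\label{s.walk}

We discretize on a lattice whose dual lies in $\Gamma$, so that no new frequencies appear. Only the first elimination of high frequencies has to be changed.

\begin{proof}[Proof of Theorem~\ref{t.walk}]
\emph{Step 1.} The walk. Let $\cT^*:=\Z[\omega]\xi_{-n}$, and let $\cT$ be the set of $x$ with $\ee_\xi(x)=1$ for all $\xi\in\cT^*$. This is a triangular lattice with spacing $s=\frac{4\pi}{\sqrt3}r^{n+J}$. Summing over its six shortest vectors $z$, define
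\begin{equation*}
L^\sharp f(x):=\frac2{3s^2}\sum_z\Big(1+\frac12\bb_a(x)\cdot z\Big)\left(f(x+z)-f(x)\right).
\end{equation*}
Identify $\cT$ with $\Z^2$ and multiply the rates by $s^2/4$. For real $a$ with $|a|<2$, we obtain a walk of the form in the theorem. Indeed, $\Gamma/\cT^*$ is free of rank $m=2n-2$ by Proposition~\ref{p.weight}(a). The numbers $\xi\cdot z/2\pi$ are algebraic for $\xi\in\Gamma$, and they are not all integers unless $\xi\in\cT^*$. So the Diophantine condition follows from Liouville's inequality.

\smallskip

\emph{Step 2.} The first elimination. We have $L^\sharp=-\mathsf q(D)+B^\sharp$, where $B^\sharp:=\sum_\xi\ee_\xi\,p_\xi\cdot\mathsf d(D)$ and
\begin{equation*}
\mathsf q(\zeta):=\frac2{3s^2}\sum_z\left(1-\cos(\zeta\cdot z)\right),\qquad\mathsf d(\zeta):=\frac1{3s^2}\sum_zz\sin(\zeta\cdot z).
\end{equation*}
These functions are $\cT^*$-periodic, and $\mathsf q\geq c\operatorname{dist}(\cdot,\cT^*)^2$. On balls of radius $n^C$ they differ from $|\zeta|^2$ and $\zeta$ by $O(n^Cs^2)$ in $C^5$. Let $\chi^\sharp$ be the $\cT^*$-periodization of $\chi$, and $G^\sharp:=(1-\chi^\sharp)/\mathsf q$. Then $\|G^\sharp\|_{C^5}+\|\mathsf d\,G^\sharp\|_{C^5}\leq C$.

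For Lipschitz $v\in\cX$, put $E^\sharp v:=\sum_{p\geq0}(G^\sharp B^\sharp)^p\tchi v$. The kernel bound in Lemma~\ref{l.expansion}, applied to each term, gives $|E^\sharp v-v|\leq o(1)\|\nabla v\|_{L^\infty}$. As before,
\begin{equation*}
L^\sharp E^\sharp v=\Delta v+\left(|\zeta|^2-\mathsf q\right)\tchi v+\sum_{p\geq1}\chi^\sharp(B^\sharp G^\sharp)^{p-1}B^\sharp\tchi v.
\end{equation*}
The frequency $\xi$ of a nonzero term of the sum is within distance $6$ of a unique $\xi^*\in\cT^*$. We replace $\ee_\xi$ by $\ee_{\xi-\xi^*}$, which changes nothing on $\cT$. This defines $\Psi^\sharp(a)$, with
\begin{equation*}
L^\sharp E^\sharp v=(\Delta+\Psi^\sharp(a))v\qquad\mbox{on }\cT.
\end{equation*}

\smallskip

\emph{Step 3.} We check~\eqref{e.sharp}. If a term with $p$ letters has $\xi^*\neq0$, then $|\xi^*|\leq2pr^{-J}$, so $\ell(\xi^*)\leq4pr^n$. The replacement thus increases its weight by a factor at most $\delta^{-4pr^n}\leq2^p$. So the terms with at least $K+2$ letters still have total norm at most $n^Ch^{K+2}$.

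The shorter terms have $\xi^*=0$ and differ from those of $\Psi(a)$ by at most $n^Cs^2$. The multiplier $(|\zeta|^2-\mathsf q)\tchi$ has norm at most $Cs^2/\delta$ and vanishes to fourth order at the origin. Since $s\leq\delta^K$, and $|z(\Psi^\sharp(a))|\leq n^C\delta^2$ as before, we obtain~\eqref{e.sharp}. The symmetry, reality and holomorphy of $\Psi^\sharp$ are clear from the construction.

Take $a^0$ from Proposition~\ref{p.orbit}. With $E^\sharp$ and $\Psi^\sharp$ in place of $E$ and $\Psi$, the statements~\eqref{e.exact} and~\eqref{e.close} hold on $\cT$ for Lipschitz $v\in\cX$. Steps 1--3 of the proof of Theorem~\ref{t.main} use only these statements, Proposition~\ref{p.orbit}, Dynkin's formula and the strong Markov property. They apply to the walk, since the overshoot $s=o(1)$ at an exit time does not affect the estimates.
\end{proof}

\end{document}
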